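\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\ep}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
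\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ad}{ad}

\title{Modularity of Abelian Surfaces with Quaternionic Multiplication over CM and Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a CM field or a totally real field. We show that every abelian surface over $K$ whose geometric endomorphism algebra is a quaternion division algebra is modular. No condition is placed on the reduction, the discriminant, the residual images or the field of definition of the endomorphisms. In particular, every fake elliptic curve over an imaginary quadratic field comes from a Bianchi newform. The result extends to abelian varieties of $\GL_2$-type that are geometrically isogenous to a power of such a surface.
\end{abstract}

\section{Statement of the theorem}

By a \emph{QM-surface} over a number field $K$ we mean an abelian surface $A/K$ such that $\End^0(A_{\overline K})$ is an indefinite quaternion division algebra $B$ over $\Q$. If all its endomorphisms are defined over $K$, then $K$ is totally imaginary and $A$ is called a \emph{fake elliptic curve}.

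Dieulefait [D] proved that a QM-surface of $\GL_2$-type over $\Q$ is modular if it has good reduction at $3$. Hasegawa, Hashimoto and Momose [HHM] had treated good reduction at an odd prime ramified in $B$. Over $\Q$ these conditions were removed by the proof of Serre's conjecture (see [KW], [R]).

Over larger fields much less was known. QM-surfaces over totally real and CM fields are \emph{potentially} modular (see [BCGP], [ACC] and [PA], Theorem 1.2). Schembri [S] verified the modularity of some individual fake elliptic curves over imaginary quadratic fields. The results of Allen, Khare and Thorne [AKT] and of Caraiani and Newton [CN] can be applied when the mod $3$ or mod $5$ image is large enough. For a fake elliptic curve with $15\mid\mathrm{disc}(B)$ this never happens, since both representations are absolutely reducible. For elliptic curves over imaginary quadratic fields, modularity was obtained in many cases in [CN], and in general in the recent preprint [O].

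We prove the following. Here \emph{weight two} means cohomological for trivial coefficients, and $r_\ell(\pi)$ is the $\ell$-adic Galois representation attached to $\pi$.

\begin{teo}\label{main}
Every QM-surface $A$ over a CM or totally real field $K$ is modular. More precisely, there are a cuspidal automorphic representation $\pi$ of $\GL_2(\A_K)$ of weight two and a two-dimensional Artin representation $\theta$, reducible or dihedral, such that
$$H^1(A_{\overline K},\Qb_\ell)\cong r_\ell(\pi)\otimes\theta\qquad\text{for every }\ell .$$
The function $L(A,s)$ is entire, and it agrees at every finite place with an automorphic $L$-function of $\GL_4(\A_K)$. If $A$ is a fake elliptic curve, one can take $\theta$ trivial, and $L(A,s)=L(\pi,s-\frac12)^2$.
\end{teo}

Remarks: The proof works at the prime $2$ and has two parts. The first is a $2$--$5$ switch, in the spirit of Wiles' $3$--$5$ switch, on a Shimura curve of discriminant $15$ and genus zero. It lifts any representation into $\GL_2(\F_2)$ to an automorphic one with potentially good reduction everywhere. The second is a $2$-adic lifting statement for such representations, with no hypothesis on the residual image.

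The second part uses several known ideas. Linking components through points of positive characteristic is due to Skinner and Wiles [SW], and was adapted to CM fields in [AKT]. Auxiliary primes with trivial Frobenius appear in [HR]. Patching of complexes is due to Calegari and Geraghty [CG], and patching with ultrafilters to Scholze [Sc2]. For its use at points with large image see [P], [NT], and for other recent work on small residual images see [T], [DT]. Section \ref{coh} is a variant of the degree shifting argument of [ACC], [CN], [AHTW], and depends on the vanishing theorem of [AHTW].

Our patched complexes may have infinite rank, so the usual argument with supports does not apply. We replace it by a trace formula for the local Chern character, of the kind found in [AL] and [DM].

\section{The proof}

\subsection{Reduction to two propositions}\label{red}

We use the normalisations of [ACC]. Frobenius elements are geometric, $\ep$ is the cyclotomic character, and isomorphisms $\Qb_\ell\cong\mathbb C$ are fixed. CM fields are totally imaginary. For regular algebraic cuspidal $\pi$, the representations $r_\ell(\pi)$ of [HLTT], [Sc1] satisfy:

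\medskip\noindent
(LG) At a finite place $v\nmid\ell$, the Weil--Deligne representation of $r_\ell(\pi)$ and the parameter of $\pi_v$ have the same semisimplification [V]. Over a CM field this also holds at $v\mid\ell$, where $r_\ell(\pi)$ is de Rham with the weights predicted by $\pi_\infty$ ([AHTW], Theorem 1.2.1).
\medskip

A representation is \emph{automorphic} if it is $r_\ell(\pi)$ for a cuspidal $\pi$ of weight two. An extension is \emph{admissible} if it is a tower of solvable Galois extensions whose top field is CM. If a representation stays irreducible over an admissible extension, it is automorphic over one field if and only if it is over the other ([ACC], Proposition 6.5.13). By class field theory, admissible extensions can be made arbitrarily large locally at finitely many rational primes, and split at finitely many others. In particular they can kill any Brauer class.

Call a two-dimensional representation \emph{dense} if its projective image is Zariski dense in $\PGL_2$. The $2$-adic $H^1$ of a fake elliptic curve $A$ is the sum of two copies of a representation $r_A$ with determinant $\ep^{-1}$, which is dense by Faltings' theorem. Moreover $A$ has potentially good reduction everywhere, because $B$ cannot act on the rational character group of a torus of rank $1$ or $2$.

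We say that $\rho:G_F\to\GL_2(\Qb_2)$ is \emph{of QM type} if $\det\rho=\ep^{-1}$ and $\rho$ agrees with some $r_A$ on an open subgroup. After an admissible extension such a $\rho$ is unramified outside $2$ and crystalline with weights $\{0,1\}$ above $2$. It is pure of weight one at all finite places. We write $\rb$ for its semisimplified reduction.

\begin{prop}\label{switch}
Let $F$ be a CM field, $\rb:G_F\to\GL_2(\F_2)$ a semisimple representation, and $\Sigma$ a set of places above $2$. Over some admissible extension there is an automorphic representation $\rho_0$ of QM type with reduction $\rb$, which is potentially ordinary exactly at the places above $\Sigma$.
\end{prop}

\begin{prop}\label{lift}
Let $\rho,\rho_0$ be of QM type over a CM field $F$. Suppose that $\rb\cong\rb_0$, and that they are potentially ordinary at the same places above $2$. If $\rho_0$ is automorphic, so is $\rho$.
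\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Write $H^1(A_{\overline K},\Qb_2)=V\otimes W$, where $W$ is the simple module of the endomorphism algebra over $\Qb_2$. The group $G_K$ acts projectively on each factor. Its image on $W$ is a finite subgroup of $B^\times/\Q^\times\subset\PGL_2(\mathbb R)$, hence cyclic or dihedral. By Tate's lifting theorem this action comes from an Artin representation $\theta$, and then $H^1=\rho\otimes\theta$.

The group $G_K$ acts by conjugation on the commutant of $B$ in the endomorphisms of $H^1(A_{\overline K},\Q_2)$. This is a $\Q_2$-form of $\ad\rho$, so $(\tr\rho)^2/\det\rho$ takes values in $\Q_2$. The character $\ep\det\rho$ has finite order. The obstruction to its being a square is a Brauer class, so over an admissible extension a finite order twist of $\rho$ is of QM type. Its reduction has determinant $1$ and traces in $\F_2$, and is therefore defined over $\F_2$. The two propositions and solvable descent give $\rho=r_2(\pi)$.

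The isomorphism for other $\ell$ follows from Chebotarev's theorem. By purity and (LG), all monodromy operators of $\pi$ vanish and all local factors agree. Thus $L(A,s)$ is either a product of two twists of $L(\pi,s-\frac12)$, or the $L$-function of a twist of a quadratic base change of $\pi$. That base change is cuspidal because $\rho$ is dense. Automorphic induction [AC] completes the proof.
\end{proof}

\subsection{A Shimura curve of genus zero}

We prove Proposition \ref{switch}. A representation $\bar r:G_F\to\GL_2(\F_5)$ is \emph{decomposed generic} as soon as there is a prime $\ell\ne5$, totally split in $F$, above which $\bar r$ is unramified with Frobenius eigenvalue ratios different from $1,\ell^{\pm1}$. We need the following result.

\medskip\noindent
(CN) Let $F$ be CM and let $r:G_F\to\GL_2(\Qb_5)$ be almost everywhere unramified with determinant $\ep^{-1}$. Suppose that at every place above $5$ it is potentially crystalline with weights $\{0,1\}$ and not potentially ordinary. Suppose that $\bar r$ is defined over $\F_5$, decomposed generic, and absolutely irreducible over $F(\zeta_5)$. Then $r$ is automorphic.
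\medskip

This combines two statements of [CN]. Proposition 6.1.5 there, based on [AKT], \S9, realises $\bar r$ on a modular elliptic curve with good supersingular reduction above $5$, over an admissible extension preserving the hypotheses. Theorem 5.2 there then lifts the automorphy to $r$.

Let $\mathfrak O$ be a maximal order in the quaternion algebra of discriminant $15$, and $\mathfrak d$ its two-sided ideal of reduced norm $15$. Let $M(2)/\Q$ be the geometrically connected Shimura curve of pairs $(A,\eta)$, where $A$ is an abelian surface with an action of $\mathfrak O$ and $\eta:\mathfrak O/2\mathfrak O\cong A[2]$ is $\mathfrak O$-linear. It carries commuting actions of $\GL_2(\F_2)$ and of the involution $w:A\mapsto A/A[\mathfrak d]$.

\emph{The curve $M=M(2)/w$ has genus zero.} At level one the orbifold Euler characteristic is $-(3-1)(5-1)/6=-4/3$, and all elliptic points have order $3$. Hence $M(2)$ has Euler characteristic $-8$. By Eichler's formula there are $h(-15)=2$ surfaces with $\End_{\mathfrak O}(A)=\Z[\frac{1+\sqrt{-15}}2]$, and each gives six points of $M(2)$. The endomorphism $\sqrt{-15}$ has kernel $A[\mathfrak d]$ and acts trivially on $A[2]$. So $w$ has at least $12$ fixed points, and Hurwitz's formula gives $8\ge2(2g(M)-2)+12$.

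Let $M_{\rb}/F$ be the twist of $M$ by $\rb$. Let $x\in M_{\rb}(F)$ be a non-CM point, represented by $(A,\eta)$ over $\overline F$. For each $g\in G_F$ there is an $\mathfrak O$-linear isogeny $\phi_g:{}^gA\to A$, unique up to sign, with kernel $0$ or ${}^gA[\mathfrak d]$. Put $n_g=1$ or $15$ accordingly. Then $\phi_g\circ g$ acts on $A[2]$ through $\rb(g)$, and on the Tate modules with reduced norm $n_g\ep(g)$. As in [R], the maps
$$g\longmapsto n_g^{-1/2}\,\phi_g\circ g$$
are multiplicative up to a cocycle with values in $\pm1$, independent of $\ell$. Over an extension killing its class in $\mathrm{Br}(F)$ we can adjust the signs. Dualising, we obtain a compatible system of two-dimensional representations with determinant $\ep^{-1}$. Its $2$-adic member $\rho_0$ is of QM type with reduction $\rb$.

Let $r$ be the $5$-adic member. It is nowhere potentially ordinary, since $5$ ramifies in the quaternion algebra. Before dualising, its image lies in the group generated by $\mathfrak O_5^\times$ and $j=\sqrt{-15}/\sqrt{15}$, where the numerator lies in $\mathfrak O_5$ and the denominator is a scalar. The semisimplified reduction factors through $\langle\F_{25}^\times,j\rangle$, with $j^2=-1$ and $jaj^{-1}=a^5$. It is defined over $\F_5$: let $j$ act on $\F_{25}$ by $z\mapsto uz^5$, with $u$ of norm $-1$.

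The projectivisation of $\bar r$ is the specialisation at $x$ of a Galois cover of $M_{\rb}$, obtained by adding level structure at the maximal ideal of $\mathfrak O_5$. By strong approximation its geometric monodromy group is the group $S_3$ generated by $j$ and the elements of norm one.

It remains to choose $x$. After an admissible extension, $M_{\rb}\cong\mathbb P^1_F$, and at each $v\mid2$ it has both potentially ordinary and potentially supersingular $F_v$-points. (Use CM points for $\Q(\sqrt{-15})$ and $\Q(\sqrt{-3})$.) Both conditions are open. Take two large primes $\ell_1,\ell_2$, totally split in $F(\zeta_5)$ and in the field of constants of the cover. By the Weil bounds, above these primes every element of $S_3$ occurs as the Frobenius on a nonempty open set of unramified local points.

There are only finitely many CM points over $F$. So weak approximation gives a non-CM point $x$ which is potentially ordinary exactly at $\Sigma$, with Frobenius of order $3$ at all places above $\ell_1$ and of order $2$ at all places above $\ell_2$. By Chebotarev's theorem infinitely many primes behave like $\ell_1$, and infinitely many like $\ell_2$. We can therefore kill the Brauer class by an admissible extension split at one prime of each kind. Then (CN) applies to $r$, and so $\rho_0$ is automorphic. \qed

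\subsection{Auxiliary primes}

The rest of this section proves Proposition \ref{lift}. After an admissible extension we may assume:
\begin{itemize}
\item $F$ contains $\sqrt{-1}$, $\sqrt{-7}$ and $\sqrt{17}$. With $d=[F^+:\Q]$, each place of $F^+$ above $2$ then splits in $F$ and has local degree at most $d/2$.
\item $\rho$ and $\rho_0$ are unramified outside $2$. Above $2$ they are crystalline and $\rb$ is trivial.
\end{itemize}
Write $\rho_0=r_2(\pi_0)$. By (LG) and purity, $\pi_0$ is unramified everywhere. Let $S$ be the set of places above a finite set of primes containing $2,3,5$ and the primes ramified in $F$.

Let $E/\Q_2$ be a large coefficient field, with integers $\cO$, uniformiser $\varpi$ and residue field $k$. We enlarge it freely, and we choose lattices on which both $\rho$ and $\rho_0$ reduce to $\rb$.

For $v\mid2$, the crystalline lifting ring with weights $\{0,1\}$ has regular generic fibre, of dimension $4+[F_v:\Q_2]$ (see [K1]). For trivial $\rb|_{G_{F_v}}$ and fixed determinant, its ordinary and non-ordinary loci are each connected ([K2], \S\S2.3--2.5). So $\rho$ and $\rho_0$ lie on one geometrically irreducible component, with ring $R_v$. For the other $v\in S$ let $R_v$ be the unramified lifting ring. Let $\cA$ be the normalisation of $\widehat\bigotimes_{v\in S}R_v$. It is a complete local domain of dimension $1+4|S|+2d$.

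Fix a nonprincipal ultrafilter on $\mathbb N$. Limits and the words ``almost all $n$'' refer to it. An \emph{auxiliary prime} is a sequence $q=(q_n)$ of places outside $S$ whose residue characteristics are $\equiv1\pmod{2^n}$ and split in $\Q(\sqrt{-7})$. A finite set $Q$ of auxiliary primes gives sets of places $Q_n$. We call $Q$ \emph{saturated} if $Q_n$ consists of all the places above some rational primes. Every $Q$ lies in a saturated set.

Let $G(Q_n)$ be the Galois group over $F$ of the maximal pro-$2$ extension of $\overline F^{\ker\rb}$ unramified outside $S\cup Q_n$. Let $\Gamma_Q$ be the completion of the ultraproduct of these groups with respect to sequences of open normal subgroups of bounded index. Thus a homomorphism from $\Gamma_Q$ to a finite group is a homomorphism from $G(Q_n)$ for almost all $n$. The ultraproduct surjects onto $\Gamma_Q$.

Frobenius lifts and tame generators give commuting elements $\sigma_q,\tau_q\in\Gamma_Q$. Killing $\tau_q$ gives $\Gamma_{Q\setminus\{q\}}$. Put $N_Q=\ker(\Gamma_Q\to\Gamma_\emptyset)$, and let $\Phi_Q$ be the Frattini subgroup of the pro-$2$ group $\ker\rb\subset\Gamma_Q$. We use two facts.

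\begin{itemize}
\item[(G1)] If $\Gamma_\emptyset$ has $m_0$ topological generators, then $\Gamma_Q$ is generated by lifts of them and by any elements congruent to the $\tau_q$ modulo $\Phi_Q$. Indeed, modulo $\Phi_Q$ these generate all conjugates of the $\tau_q$, hence $N_Q$, and Frattini's argument applies. The same holds for $G(Q_n)$.
\item[(G2)] Every $\gamma\in\Gamma_Q$ with $\ep(\gamma)=1$ is the image of $\sigma_q$ for a new auxiliary prime $q$. This is Chebotarev's theorem, applied for each $n$.
\end{itemize}

Let $X_Q$ be the spectrum of the universal lifting ring of $\rb|_{\Gamma_Q}$, base changed to $\cA$ over the local lifting rings at $S$. The determinant is not fixed. We have $\rho,\rho_0\in X_Q$, and $X_Q$ is closed in $X_{Q\cup Q'}$. Write $\rho_x$ for the representation at a point $x$. We call $q$ \emph{regular} at $x$ if $\rho_x(\sigma_q)$ has distinct eigenvalues.

Two $2\times2$ matrices commute exactly when they are linearly dependent modulo scalars. So let $V\subset M_2(\cO)$ be a direct summand of rank $r\ge2$ containing $1$. The commuting pairs in $V$ form a determinantal scheme, flat of relative dimension $r+2$, with geometrically normal and integral fibres.

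Let $\cA_Q$ be the completed tensor product of $\cA$ with the completed local rings of this scheme for $V=M_2(\cO)$ at the points $(\rb(\sigma_q),1)$, $q\in Q$. It is a normal domain. Put
$$e(Q)=2|Q|-2d+5 .$$

\begin{lem}\label{pres}
The scheme $X_Q$ is defined in some $\Spec\cA_Q[[z_1,\dots,z_m]]$ by at most $\dim\cA_Q+m-e(Q)+4$ equations. Every irreducible component through $\rho_0$ has dimension at least $e(Q)$.
\end{lem}

\begin{proof}
Allow ramification at one more fixed place $u$, and put $T=S\cup Q_n$. The deformations framed at $T$, relative to the local lifting rings, are controlled by the fibre of
$$R\Gamma(G_{F,T\cup\{u\}},\ad\rb)\to\bigoplus_{v\in T}R\Gamma(F_v,\ad\rb).$$
Its $H^0$ vanishes. Its $H^3$ vanishes by Poitou--Tate duality, since $u\notin T$. The Euler characteristic formulas then give $h^1-h^2=-4d$. Add a global frame and remove the frames at $T$. We get a presentation in which generators minus relations is at least $4-4d-4|T|$. Both numbers are bounded, so we may pass to the limit and base change to $\cA$.

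All components of the resulting scheme have dimension at least $\dim\cA_Q+4-4d-4|T|=e(Q)$. The four equations $\tau_u=1$ cut out $X_Q$. These equations hold on every component through $\rho_0$. Indeed, the eigenvalues of $\tau_u$ are roots of unity, hence equal to $1$ on such a component. By the purity of $\rho_0$, the ratio of the Frobenius eigenvalues at $u$ is generically not $(\mathrm Nu)^{\pm1}$, and so $\tau_u=1$.
\end{proof}

\begin{lem}\label{smooth}
(a) Let $x\in X_Q$ be a dense point whose residue field $\kappa$ is a local field. There is a set $Q'$ of new auxiliary primes with the following property. If a component of $X_{Q\cup Q'}$ contains $x$ and $\rho_0$, then it has dimension $e(Q\cup Q')$, and $X_{Q\cup Q'}$ is normal at $x$.

(b) Suppose that $\rho,\rho_0$ lie on one component of $X_Q$. Then a single saturated $Q'$, regular at both points, works for both. Moreover, at each of them $X_{Q'}$ is normal and its component has dimension $e(Q')$, and every $q\in Q$ is generically regular on that component.
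\end{lem}

\begin{proof}
(a) The restriction of $\rho_x$ to $\Gamma'=\ker\ep$ is dense. Let $\xi\in H^1(\Gamma_Q,\ad\rho_x(1))$ be nonzero on $\Gamma'$. It defines a nontrivial first order deformation of an absolutely irreducible representation. Hence $f(\gamma)=\tr(\xi(\gamma)\rho_x(\gamma))$ is not identically zero on $\Gamma'$.

Every component of the Zariski closure of $(\xi,\rho_x)(\Gamma')$ surjects onto $\PGL_2$. So we can choose $\gamma\in\Gamma'$ with $f(\gamma)\ne0$ and with distinct eigenvalues. Then $\xi$ is locally nonzero at the prime given by (G2). Repeating this, we find $Q'$ such that the classes locally trivial at $Q'$ form $H^1(\Gamma_Q/\Gamma',\kappa(1))$. As $\Gamma_Q/\Gamma'\cong\Z_2$, this space has dimension $h^0(\Gamma_Q,\ad\rho_x(1))$.

Put $T=S\cup Q$. Apply the Greenberg--Wiles formula to the finite quotients of a lattice in $\ad\rho_x$, for almost all $n$, and compare the growth of the lengths. The classes in $H^1(\Gamma_{Q\cup Q'},\ad\rho_x)$ that are locally trivial at $T$ form a space of dimension
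$$1-\sum_{v\in T}h^0_v+2|Q'|-4d,$$
where $h^0_v$ is the dimension of the local invariants.

Let $X^+$ be $X_{Q\cup Q'}$ with an extra frame at each $v\in T$. This adds $4|T|$ formal variables. The new frames give a map $X^+\to\Spec\cA_Q$, whose relative tangent space at $x$ has dimension $t=4+2|Q'|-4d$ by the formula above.

Embed $X^+$ in $\Spec\cA_Q[[z_1,\dots,z_m]]$, and choose $m-t$ of its equations with independent differentials at $x$. Near $x$ their zero scheme is flat over $\cA_Q$ with regular fibres, hence normal. Its component through $x$ has dimension $\dim\cA_Q+t=e(Q\cup Q')+4|T|$. Under the hypothesis of (a), Lemma \ref{pres} shows that $X^+$ coincides with this scheme at $x$.

(b) In characteristic zero, $\xi$ stays nonzero on subgroups of finite index. Let $\widetilde F$ be the Galois closure of $F$. Take $\gamma$ in a finite index subgroup of the ultrapower of $G_{\widetilde F(\mu_{2^\infty})}$ on which $\xi$ and the $G_\Q$-conjugates of $\rho,\rho_0$ together have connected Zariski closure. We can then also require that all these conjugates have distinct eigenvalues at $\gamma$. Chebotarev's theorem over $\Q$ gives a saturated $Q'$.

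For the last assertions, base change the map $X^+\to\Spec\cA_Q$, which is flat with regular fibres at our two points, to the locus $\tau_q=1$ $(q\in Q)$. This locus has codimension $2|Q|$. Its ring is a power series ring over $\cA$ in the entries of the $\sigma_q$.
\end{proof}

\subsection{Joining the two representations}

\begin{prop}\label{join}
For some $Q$, the points $\rho$ and $\rho_0$ lie on one irreducible component of $X_Q$.
\end{prop}

\begin{proof}
We construct a highly connected closed subset of some $X_Q$ that contains both points and has few non-dense points. Let $a$ be a large integer. The letter $C$ denotes constants independent of $a$ and $E$.

We bound dimensions as follows. An irreducible closed set of lifts in characteristic $2$ has dimension at most the transcendence degree over $k$ of the matrix entries of a set of topological generators. Indeed, it lies in a completion of the variety that these entries define. We also use B.~H.~Neumann's lemma: a group is not a finite union of cosets of subgroups of infinite index.

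\medskip\noindent\emph{Step 1: reducible lifts.}
Let $\cB_Q$ be the reduced space of lifts in characteristic $2$ of the form $\left(\begin{smallmatrix}\chi&*\\0&\chi^{-1}\end{smallmatrix}\right)$, taken over the at most two diagonal forms of $\rb$. It is empty if $\rb$ is absolutely irreducible. Every reducible lift of determinant one over a local field of characteristic $2$ is conjugate to a point of $\cB_Q$. Adding a prime $q$ raises $\dim\cB_Q$ by at most $2$, since $\tau_q=1$ is given by two equations. We claim that $q$ can be chosen with
\begin{equation}\label{borel}
\dim\cB_{Q\cup\{q\}}\le\max(\dim\cB_Q+1,\ m_0+|Q|+3).
\end{equation}
A component of $\cB_Q$ on which $\chi(\ker\ep)$ is finite has dimension at most $m_0+|Q|+1$. By Neumann's lemma and (G2), choose $q$ with $\chi(\sigma_q)\ne1$ generically on all the other components.

Now cut $\cB_{Q\cup\{q\}}$ by $\chi(\tau_q)=1$. On a component of the cut, either $\tau_q=1$, or $\tau_q$ is generically a nontrivial unipotent. In the first case the component lies in $\cB_Q$. In the second, commutation forces $\chi(\sigma_q)=1$, and one more equation brings us into $\cB_Q\cap\{\chi(\sigma_q)=1\}$. This proves (\ref{borel}).

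We thus obtain a set $Q_1$ of $5a$ primes with $\dim\cB_{Q_1}\le5a+C$.

\medskip\noindent\emph{Step 2: further primes.}
We add sets $Q_2$ and $Q_3$ of $a$ and $4a$ primes, with a bijection $v\mapsto q(v)$ from $Q_2\cup Q_3$ to $Q_1$. For $v\in Q_2$ let $\sigma_v$ map to $\tau_{q(v)}$. Then $\dim\cB_{Q_1\cup Q_2}\le7a+C<8a$.

Write $N=N_{Q_1\cup Q_2}$ and $N'=N\cap\Phi_{Q_1\cup Q_2}$. Let $\cB^\circ\subset\cB_{Q_1\cup Q_2}$ be the open set where $N$ has nonabelian image. At a point of $\cB^\circ$ the group $\chi(N)$ is nontrivial and torsion free. So $N'$ is Zariski dense in the Borel subgroup, and both $\chi(N')$ and the image of $[N',N']$ are infinite.

Let $W$ be closed in $\cB^\circ$, and let $q\in Q_1$. By Neumann's lemma, choose $\alpha\in\tau_qN'$ with $\chi(\alpha)\ne1$ at the generic points of $W$. Then choose $\beta\in[N',N']$ with $\alpha\beta\ne1$ at the generic points of $W\cap\{\chi(\alpha)=1\}$. Since $\chi(\alpha\beta)=\chi(\alpha)$, the condition $\alpha\beta=1$ lowers the dimension of the closure of $W$ by at least two. Doing this $4a$ times, we choose $Q_3$ so that each $\sigma_v$ maps into $\tau_{q(v)}N'$ and
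\begin{equation}\label{empty}
\cB^\circ\cap\{\sigma_v=1\text{ for all }v\in Q_3\}=\emptyset .
\end{equation}

Put $Q=Q_1\cup Q_2\cup Q_3$. For $v\in Q_2\cup Q_3$ the elements $\sigma_v,\tau_v$ lie in $N_Q$. By the argument for (G1), they generate $\Gamma_Q$ together with $m_0$ further elements.

\medskip\noindent\emph{Step 3: a closed subset.}
Choose direct summands $V_v\subset M_2(\cO)$ containing $1$, of rank $3$ for $v\in Q_2$ and rank $2$ for $v\in Q_3$. They define lines and points in the plane $\mathbb P(M_2(k)/k)$. Enlarging $k$, we take these distinct, with no three lines concurrent and no three points collinear. Define $Z\subset X_Q$ by
$$\det=\ep^{-1},\qquad\sigma_v,\tau_v\in V_v\quad(v\in Q_2\cup Q_3).$$
It contains $\rho$ and $\rho_0$, which are trivial on $N_Q$.

The conditions $V_v$ replace $\cA_Q$ by a quotient domain of codimension $a+8a$. The determinant costs $m_0+10a$ equations. Since $e(Q)=20a-2d+5$, Lemma \ref{pres} presents $Z$ as the zero set of $r$ elements in a complete local domain of dimension at least $r+a-C$. By Grothendieck's connectedness theorem ([G], XIII.2.1), any two components of $Z$ are joined by a chain of components whose consecutive intersections have dimension at least $a-C-1$.

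\medskip\noindent\emph{Step 4: the non-dense points of $Z\otimes k$ form a closed set of dimension at most $C$.}
A non-dense subgroup of $\SL_2$ is reducible, normalises a torus, or is finite. A finite $2$-subgroup in characteristic $2$ is unipotent and abelian. So a point is non-dense exactly when it is absolutely reducible on the intersection of $\ker\rb$ with all open subgroups of index two. This is a closed condition.

Let $W$ be an irreducible closed set of such points, with generic point $y$. Suppose first that $\rho_y(N_Q)$ is abelian or normalises a torus. Then it lies in the union of two $2$-dimensional subspaces of the matrix algebra over $\overline{\kappa(y)}$. By general position, each of them is contained in at most three of the $V_v$. Any other $V_v$ meets them in lines, which contain only finitely many matrices of determinant one. So, with at most six exceptions $v$, the matrices $\sigma_v,\tau_v$ are algebraic over a field of definition of the two subspaces. The transcendence degree bound gives $\dim W\le C$.

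Otherwise $\rho_y$ is reducible. Its Borel algebra contains $V_v$ for at most two $v\in Q_3$, and $\sigma_v=\tau_v=1$ on $W$ for the other $v\in Q_3$. Impose these equations at the exceptional primes too. This lowers the dimension by at most $16$. By (\ref{empty}), the image of $N_Q$ is abelian at all points of the resulting set over local fields, hence at all its points. The first case applies to its components, and again $\dim W\le C$.

\medskip\noindent\emph{Step 5: merging components.}
For large $a$, Steps 3 and 4 give a chain of components $Z_0\ni\rho_0,\ Z_1,\dots,Z_b\ni\rho$ of $Z$ such that each $Z_i\cap Z_{i+1}$ contains a dense point $x_i$ over a local field.

Suppose that, after enlarging $Q$, some component of $X_Q$ contains $Z_0,\dots,Z_i$. Enlarge $Q$ again by Lemma \ref{smooth}(a) for $x_i$. A component containing $Z_0,\dots,Z_i$ is then the only component through $x_i$, so it contains $Z_{i+1}$. Induction finishes the proof.
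\end{proof}

\subsection{Complexes of unbounded rank}

We have no bound on the mod $2$ cohomology at level $Q_n$. The next lemma makes such a bound unnecessary.

Let $R=\cO[[z_1,\dots,z_m]]$. A \emph{limit matrix} over $R$ is a sequence of finite matrices over $R$, of arbitrary sizes, taken modulo sequences whose entries tend to $0$ uniformly. Equivalently, it is a power series whose coefficients are limit matrices over $\cO$. Limit matrices can be multiplied and differentiated. As $R$ is compact, a square limit matrix has a trace in $R$, namely the limit of the traces, and $\tr(AB)=\tr(BA)$.

A \emph{limit complex} $\cC$ is a bounded complex whose differential $D$ is given by limit matrices. From now on, a \emph{point} of $\Spec R$ is one with values in a finite extension of $E$, and ``near'' refers to the $2$-adic topology. The fibre $\cC(y)$ at a point $y$ is a complex of Banach spaces: its terms are bounded sequences of vectors modulo null sequences. We say that $\cC$ has \emph{amplitude $s$} at $y$ if $H^*(\cC(y))$ is nonzero, finite-dimensional, and confined to $s+1$ consecutive degrees.

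\begin{lem}\label{rigid}
Let $\fa\subset R$ be an ideal each of whose elements has a power that is null-homotopic on $\cC$.

(a) If $H^*(\cC(y))$ is finite-dimensional, then on a small polydisc around $y$ the complex $\cC$ is homotopy equivalent to a finite free complex $L$ with $L(y)=H^*(\cC(y))$. In particular, acyclicity of the fibre is an open condition.

(b) Suppose that $\cC$ has amplitude $s$ at $y$, and that $V(\fa)$ has codimension at least $s$ at $y$. Then the support of $H^*(L)$ has codimension $s$ at $y$, and $\cC$ has amplitude $s$ at every point of this support. Moreover, $V(\fa)$ has an irreducible component $W\ni y$ of codimension $s$ such that $\cC(y')$ is not acyclic for any point $y'$ of $W$.
\end{lem}

\begin{proof}
(a) The differentials of $\cC(y)$ have closed image, by the open mapping theorem. Put their matrices in Smith normal form. Closedness means that, for some $\nu$, the elementary divisors not dividing $\varpi^\nu$ tend to $0$. So, after inverting $2$, there is a limit matrix $g$ with $DgD=D$ and $gDg=g$.

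Put $h=g(1-gD)$. Then $h^2=0$, and $1-Dh-hD$ is an idempotent whose image is the cohomology. It has finite rank, so it factors through $H^*(\cC(y))$ by limit matrices. Now apply the homological perturbation lemma to $D-D(y)$. Its geometric series converge on a small polydisc, and they exhibit $L$ as a deformation retract of $\cC$.

(b) The support of $H^*(L)$ lies in $V(\fa)$. Let $\widehat R_y$ be the completed local ring at $y$. By the acyclicity lemma (see [CG], Lemma 6.2), over $\widehat R_y$ the complex $L$ resolves a nonzero module $M$ whose support has pure codimension $s$. This gives the first assertion.

Let $\mathfrak P$ be a minimal prime of $M$, and put $\fp=\mathfrak P\cap R$. By flatness $\fp$ has height at most $s$. It contains $\fa$, so it has height $s$ and is minimal over $\fa$. Put $W=V(\fp)$.

Choose regular parameters $u_1,\dots,u_s$ of $R_\fp$. By the Jacobian criterion in characteristic zero, there are derivations $\partial_1,\dots,\partial_s$ in the $R_\fp$-span of $s$ of the $\partial/\partial z_j$ with $\partial_ju_i=\delta_{ij}$. They commute. For large $\nu$ we have $u_i^\nu=Dh_i+h_iD$ over $R_\fp$. Define
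$$\omega=\str\bigl(h_1\cdots h_s\,(\partial_1D)\cdots(\partial_sD)\bigr)\in R_\fp/(u_1^\nu,\dots,u_s^\nu),$$
where $\str$ is the alternating sum of the traces. Note that $\str$ kills null-homotopic maps. Also $\partial_jD$ anticommutes with $D$, and so does $h_i$ modulo $u_i^\nu$.

We compute $\omega$ near an arbitrary point $y'$ of $W$. Localise $\widehat R_{y'}$ at a minimal prime over $\fp$, and complete. The resulting ring $\Lambda$ is faithfully flat over $R_\fp$. By Taylor expansion $\Lambda=\kappa[[u_1,\dots,u_s]]$, where $\kappa$ is a field of characteristic zero killed by the $\partial_j$. The following statements hold over $\Lambda$.

\emph{First, $\omega$ does not depend on the $h_i$.} A change of $h_i$ changes $\omega$ by the supertrace of a chain endomorphism of the complex modulo $(u_j^\nu)_{j\ne i}$. This supertrace is killed by $u_i^\nu$, which is null-homotopic. But $u_i^\nu$ is a nonzerodivisor modulo the other $u_j^\nu$, so the supertrace is zero.

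\emph{Second, $\omega$ is unchanged on passing to a deformation retract.} The $h_i$ can be transported to the retract. Differentiating the identity $D\iota=\iota D$, for the inclusion $\iota$, shows that the $\partial_jD$ correspond up to homotopy. So the two products correspond up to homotopy modulo $(u_1^\nu,\dots,u_s^\nu)$.

\emph{Third, for a finite free resolution of a module of finite length $\lambda$,}
\begin{equation}\label{res}
\omega=\pm\lambda\,(u_1\cdots u_s)^{\nu-1}.
\end{equation}
Replacing $\nu$ by $\nu+1$ multiplies both sides by $u_1\cdots u_s$. This operation is injective between the two quotient rings, so we may take $\nu$ large. We may also use any resolution, since all of them retract onto the minimal one. Take one filtered by $\lambda$ Koszul complexes on $u_1,\dots,u_s$. Each $u_i$ is homotopic, by a filtered homotopy, to a map lowering the filtration. Hence for large $\nu$ the $h_i$ can be chosen filtered, and $\omega$ is the sum over the graded pieces. On a Koszul complex, $\partial_jD$ is contraction with the $j$th basis vector, and $h_i$ is $u_i^{\nu-1}$ times exterior product with the $i$th. This gives (\ref{res}).

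At $y$ and $\mathfrak P$, formula (\ref{res}) shows that $\omega\ne0$. If $\cC(y')$ were acyclic, then by (a) the complex would retract onto $0$ near $y'$. Faithful flatness would then give $\omega=0$.
\end{proof}

\subsection{The patched cohomology}\label{coh}

Let $Y_U$ be the locally symmetric space of $\GL_2/F$ of level $U$, as in [ACC]. It has dimension $4d-1$. By results of Harder and Borel, the systems of Hecke eigenvalues in $H^*(Y_U,\Qb_2)$ with irreducible Galois representation are cuspidal of weight two, and occur only in degrees $d,\dots,3d-1$. Fix a neat $U$ which is a small principal congruence subgroup at the odd places of $S$ and is maximal elsewhere.

For $v\nmid2$ and $w$ in the Weil group of $F_v$, let $t_w$ be the element of the integral Bernstein centre whose value on an irreducible representation is the trace of $w$ on its Tate-normalised parameter (see [HM], or [FS], IX.7). These elements act at every level, and they are compatible with twists and with parabolic induction. Identities between them can be checked in characteristic zero.

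Let $Q$ be saturated. Choose the $\sigma_q,\tau_q$ compatibly with complex conjugation $c$, and put
$$\Omega=\{\sigma_q^j,\tau_q^j:\ q\in Q,\ j=\pm1,\pm2\}.$$
Let $\T_n$ be the $\cO$-algebra generated by the spherical operators outside $S\cup Q_n$ and by the $t_w$ for $w\in\Omega$. Let $\fm$ be its maximal ideal defined by $\rb$.

For $J\subset Q$ define $U_n^J\subset U$ as follows. At each place of $J_n$, take the kernel of the map from the Iwahori subgroup onto $(\Z/2^n)^2$ given by the diagonal entries. Choose generators $\delta_{q,1},\delta_{q,2}$ of the two factors so that, at this level,
\begin{equation}\label{diam}
t_{\tau_q^j}=\delta_{q,1}^j+\delta_{q,2}^j .
\end{equation}
The complex $C_n^J=R\Gamma(Y_{U_n^J},\cO/\varpi^n)_\fm$ is perfect over the group ring of the $\delta$'s. We represent it by the invariants in an injective complex of smooth representations. Then $\T_n$ acts by commuting chain maps.

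By [Sc1], \S V.4, the spherical Hecke algebra of $\bigoplus_JH^*(C_n^J)$ carries a two-dimensional determinant of $G_{F,S\cup Q_n}$ with the expected Frobenius polynomials, modulo a nilpotent ideal of exponent independent of $n$. This determinant factors through $G(Q_n)$ (see [Ch], \S3).

By (G1), all the $G(Q_n)$ are quotients of one finitely generated free profinite group. Choose a power series ring $P$ over $\cO$ surjecting onto the ring of deformations of the determinant of $\rb$ for this free group. Lift the images of the variables of $P$ to operators in $\fm$. Put
$$R=P[[\,x_w-a_w\ (w\in\Omega),\ \ \delta_{q,i}-1\ (q\in Q,\ i=1,2)\,]],$$
where $a_w\in\cO$ lifts $\tr\rb(w)$, and let $x_w$ act as $t_w$. Let $g$ be the number of variables of $R$ other than the $\delta$'s. Let $R^J$ be the quotient of $R$ in which $\delta_{q,i}=1$ for $q\notin J$.

Adjoin these $g$ variables to $C_n^J$, and form the Koszul complex on the differences between the variables and their operators. This is a perfect complex over $R^J/(\varpi^n,\delta_{q,i}^{2^n}-1)$, in a fixed range of degrees, with cohomology $H^*(C^J_n)$. Finite free models of these complexes define a limit complex $\cC^J$ over $R^J$.

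Let $\fa^J\subset R^J$ be the ideal of limits of sequences $f_n$ with $f_nH^*(C_n^J)=0$. A fixed power of such an $f_n$ is null-homotopic, so Lemma \ref{rigid} applies to $\fa^J$.

Let $y$ be a point of $V(\fa^J)$. For some $k_n\to\infty$, its reduction modulo $\varpi^{k_n}$ kills the annihilator of $H^*(C_n^J)$. The nilpotent ideals have bounded exponent. So, after dividing $k_n$ by a constant, $y$ gives homomorphisms $\varphi_n:\T_n\to\cO/\varpi^{k_n}$ and determinants of $G(Q_n)$. Their limit is the determinant of a semisimple representation $\rho_y$ of $\Gamma_Q$. If $J$ is saturated, Scholze's theorem for $S\cup J_n$ shows that $\rho_y$ factors through $\Gamma_J$.

Let $y_0$ and $y_1$ be the points of $\Spec R^\emptyset$ defined by $\rho_0$ and $\rho$ respectively, with $x_w$ equal to the trace of $w$.

\begin{prop}\label{lgc}
Let $y\in V(\fa^J)$ be sufficiently near $y_0$. Then $\rho_y$ is semistable at each $v\mid2$, with weights in a fixed interval, and
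\begin{equation}\label{trace}
x_w(y)=\tr\rho_y(w)\qquad(w\in\Omega).
\end{equation}
\end{prop}

\begin{proof}
Say that $y$ \emph{occurs} in a sequence of $\T_n$-modules $M_n$ if $\varphi_n(t_n)\to0$ whenever $t_nM_n=0$. Occurrence in a subquotient implies occurrence. For a filtration of bounded length, occurrence implies occurrence in some graded piece. If the $M_n$ are finite over $\cO$, occurrence in $M_n$ implies occurrence in $M_n/\varpi^{m_n}$ for large $m_n$, by the Artin--Rees lemma.

Fix $v\mid2$, above a place $\bar v$ of $F^+$. Fix a prime $\ell$, totally split in $F$ and prime to $S$. Let $\psi=(\psi_n)$ be a sequence of characters of $G_F$ of order dividing $4$, locally trivial above $2$ and $\ell$. Shrink the levels to principal congruence subgroups at $Q_n$ and at the places where $\psi_n$ ramifies. Discard the spherical operators above the corresponding rational primes. By the Hochschild--Serre spectral sequence, $y$ still occurs in the cohomology.

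\medskip\noindent\emph{Step 1: integral coefficients.}
Let $U_*$ be the product of the groups $\GL_2(\cO_{F_{v'}})$ over the places $v'\mid2$ not above $\bar v$. Consider all sequences of levels $U'_n$ obtained by further shrinking inside $U_*$, and all exponents $m_n$. Let $i$ be the largest degree such that $y$ occurs in some $H^i(Y_{U_n'},\cO/\varpi^{m_n})$.

For $U''$ normal in $U'$, the cochains of $Y_{U'}$ are the derived coinvariants of those of $Y_{U''}$. This gives a spectral sequence
$$H_b\bigl(U'/U'',H^{j+b}(Y_{U''},-)\bigr)\Longrightarrow H^j(Y_{U'},-).$$
It shows that $y$ keeps occurring in degree $i$ at deeper normal levels. It also shows that $y$ does not occur in $H^{i+1}(Y_{U_n'},V)$ for any $\cO$-lattice $V$ with an action of $U_*$. To see this, reduce $V$ modulo a high power of $\varpi$ and choose $U''$ acting trivially.

Given $V\ne0$, take $U_n'$ acting trivially on $V/\varpi^{m_n}$. The exact sequence $H^i(V)\to H^i(V/\varpi^{m_n})\to H^{i+1}(V)$ shows that $y$ occurs in $H^i(Y_{U_n'},V)$.

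\medskip\noindent\emph{Step 2: the Siegel boundary.}
Let $\widetilde Y$ be the locally symmetric space of the quasi-split group $U(2,2)/F^+$, of complex dimension $4d$. Choose its level neat, hyperspecial at $\bar v$ and above $\ell$, and meeting the Siegel parabolic in a semidirect product with Levi part $U_n'$. Its Borel--Serre boundary has an open piece $Y_P$ which is a torus bundle over $Y_{U_n'}$, with a zero section and fibres of dimension $4d$.

The unitary Hecke operators act on the Leray spectral sequence of this bundle through the Satake map. On parameters this map is $r\mapsto r\oplus r^{c,\vee}\ep^{-3}$ (see [ACC], \S\S2.1--2.4). We use the spherical operators with residue characteristic split in $\Q(\sqrt{-7})$, together with the operators $\tilde t_w$ of $\GL_4$ for $w\in\Omega$. The latter act as $t_w+\ep^{-3}(w)t_{(w^c)^{-1}}$.

The cohomology of the fibre in degree $j$ is $\bigwedge^j(H_{\bar v}\oplus H_*)$, where the two summands come from $\bar v$ and from the other places above $2$. The rank of $H_{\bar v}$ is at most that of $H_*$. Hence for $j=4d-i$ there is a nonzero direct summand of the form
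$$\textstyle\bigwedge^jH_*\qquad\text{or}\qquad\det H_{\bar v}\otimes\bigwedge^{j'}H_* .$$
The first is a lattice $V$ as in Step 1. The second is such a lattice tensored with $\det(H_{\bar v}\oplus H_*)=(\mathrm N_{F/\Q}\det)^{\pm2}$, and this factor only twists the Hecke action by $\ep^{\pm2}$.

Multiplication by $2$ on the fibres acts by $2^j$ on the $j$th row of the spectral sequence. So all differentials are killed by a fixed nonzero integer. Multiplying also by $\psi\circ\det$, we find that the eigenvalue system $\tilde y$ corresponding to
$$\tilde\rho=\rho_y\psi\ep^{\mu}\oplus(\rho_y\psi\ep^{\mu})^{c,\vee}\ep^{-3},\qquad\text{for some }\mu\in\{0,\pm2\},$$
occurs in $H^{4d}(Y_P,\cO)$. Here $\tilde\rho$ is a representation of the ultrapower of $G_F$.

The system $\tilde y$ does not occur in $H^*(\partial Y_P,\cO)$. Indeed, $\partial Y_P$ consists of Borel strata, which are nilmanifold bundles over the spaces of the maximal torus. Let $u$ be a place that splits completely in a large enough ray class field. Then the translations at $u$ act trivially on the Leray terms modulo $\varpi^m$. So the operator giving the trace of Frobenius at $u$ acts on them as $1+\mathrm Nu+\mathrm Nu^2+\mathrm Nu^3$.

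On the other hand, $\rho_y$ is irreducible for $y$ near $y_0$. So some product of commutators $\gamma$ has $\tr\tilde\rho(\gamma)\ne4$. Choosing $u=u_n$ with Frobenius approximating $\gamma$ proves the claim.

Thus $\tilde y$ occurs in the image of $H_c^{4d}(Y_P,\cO)\to H^{4d}(Y_P,\cO)$. This map factors through $H^{4d}(\partial\widetilde Y,\cO)$, so $\tilde y$ occurs there.

\medskip\noindent\emph{Step 3: characteristic zero.}
Let $\Delta$ be the spherical operator $\prod_{u\mid\ell}\prod_{a\ne b}(\alpha_{u,a}/\alpha_{u,b}-\ell)$, written in Satake parameters. The vanishing theorem of [AHTW], \S2.2, refines those of Caraiani--Scholze and Koshikawa. It gives positive integers $M,\nu$, depending only on $F$ and $\ell$, such that $M\Delta^\nu$ kills $H^j(\widetilde Y,\cO/\varpi^m)$ for $j<4d$ and $H_c^j(\widetilde Y,\cO/\varpi^m)$ for $j>4d$, for all $m$. It therefore kills $H_c^{4d+1}(\widetilde Y,\cO)$ and the torsion of $H^{4d}(\widetilde Y,\cO)$.

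For $\rho_y=\rho_0$, the ratios of the Frobenius eigenvalues of $\tilde\rho$ above $\ell$ have weights divisible by $4$. None of them equals $\ell$. Hence $\Delta(\tilde y)\ne0$ for $y$ near $y_0$, and $\tilde y$ occurs in $H^{4d}(\widetilde Y,\Qb_2)$.

By the Borel--Serre stratification, this space has a filtration of bounded length whose graded pieces come from the interior cohomology of $U(2,2)$ and of its Levi subgroups. These pieces are semisimple. To each of their eigenvalue systems $\lambda$ is attached a four-dimensional representation $r_\lambda$ of $G_F$. It is semistable at $v$ with weights in $[0,3]$, and $\lambda(\tilde t_w)=\tr r_\lambda(w)$. For the unitary factors this follows from base change and the conjugate self-dual theory (see [ACC], Theorem 2.3.3). For the Levi subgroup $\GL_2/F$ it is (LG).

After decreasing $k_n$, the system $\tilde y$ modulo $\varpi^{k_n}$ therefore factors through the image of the Hecke algebra in $\prod_\lambda\Qb_2$. By Chebotarev's theorem it sends $(\tr r_\lambda)_\lambda$ to the $n$th approximation of $\tr\tilde\rho$.

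\medskip\noindent\emph{Step 4: conclusion.}
Put $f(w)=x_w(y)-\tr\rho_y(w)$. Since $\ep(w)=1$ in the limit, Step 3 gives
$$\psi(w)f(w)+\psi(w^c)^{-1}f((w^c)^{-1})=0\qquad(w\in\Omega).$$
By Kummer theory we can choose $\psi$ trivial at $q^c$, with $\psi(\sigma_q)=\psi(\tau_q)=\sqrt{-1}$. Comparison with $\psi=1$ proves (\ref{trace}).

Now take $\psi=1$. Let $\mathcal E_n$ be the image of $\cO[G_F]$ in $\prod_\lambda\End(r_\lambda)$. It is a lattice in a semistable representation of $G_{F_v}$ with weights in $[0,3]$.

Let $b_n\in\ker(\cO[G_F]\to\mathcal E_n)$, and let $b$ be the limit of its images under the approximations of $\tilde\rho$. Then $b$ lies in the algebra spanned by $\tilde\rho$, and $\tr(b\tilde\rho(\gamma))=0$ for all $\gamma$. This algebra is semisimple of characteristic zero, so $b=0$.

It follows that for each $m$ and almost all $n$, the reduction of $\rho_y\ep^\mu$ modulo $\varpi^m$ is an $\mathcal E_n$-module. It is therefore a quotient of $\mathcal E_n^2$. By Liu's theorem [L], a representation is semistable with weights in a given interval if all its reductions are quotients of lattices in such representations. This finishes the proof.
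\end{proof}

\begin{lem}\label{level}
Let $q\in J$, and let $y$ be a point of $\Spec R^{J\setminus\{q\}}$. Suppose that $x_{\sigma_q^j}(y)=\alpha^j+\beta^j$ for $j=1,2$, with $\alpha\ne\beta$. Then
$$H^*(\cC^J(y))\cong H^*(\cC^{J\setminus\{q\}}(y))^{2}.$$
\end{lem}

\begin{proof}
Setting $\delta_{q,i}=1$ gives Iwahori level at $v=q_n$. Consider the two degeneracy maps from maximal level to Iwahori level, and the two trace maps in the other direction. With the usual normalisation, their composite is a $2\times2$ matrix with determinant
$$z=(\mathrm Nv+1)^2S_v-T_v^2 .$$
Composing with the adjugate matrix gives maps in both directions whose two composites are the central element $z$. At Iwahori level this is an identity in the Iwahori--Hecke algebra. It holds because it holds on generic unramified principal series.

These maps commute with all our operators, so they pass to the limit complexes. We have $T_v=t_{\sigma_q}$ and $2\,\mathrm Nv\,S_v=t_{\sigma_q}^2-t_{\sigma_q^2}$, and $\mathrm Nv\to1$. So $z$ acts on the cohomology of the fibres as $-(\alpha-\beta)^2\ne0$.
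\end{proof}

\subsection{End of the proof}

By Proposition \ref{join}, choose a saturated $Q_0$ such that $\rho,\rho_0$ lie on one component of $X_{Q_0}$. Choose $Q'$ by Lemma \ref{smooth}(b), and put $Q=Q_0\cup Q'$ and $s=g+2d-1$. Suppose that $\rho$ is not automorphic.

The level of $\cC^\emptyset$ is independent of $n$. The cohomology of $\cC^\emptyset(y)$ is thus computed by a spectral sequence, starting from the Koszul cohomology of $g$ commuting operators on the finite-dimensional space $H^*(Y_U,E)_\fm$. Only the eigenvalue systems whose Galois representation gives the point $y$ contribute. Hence $\cC^\emptyset$ has amplitude $s$ at $y_0$, and $\cC^\emptyset(y_1)$ is acyclic. By Lemma \ref{level}, the same holds for $\cC^{Q'}$.

For $J=Q'$ or $Q$, let $\cD_J$ be the germ at $\rho_0$ of the rigid space of determinants coming from $X_J$. Near the absolutely irreducible point $\rho_0$, the generic fibre of $X_J$ is smooth over $\cD_J$ of relative dimension $3$. By Lemma \ref{smooth}, $\cD_J$ is normal of dimension
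$$e(J)-4=2|J|-2d+1 .$$

By purity, every representation near $\rho_0$ is unramified at the odd places of $S$. By purity and [K1], every nearby representation that is semistable at $v\mid2$ with bounded weights is crystalline and lies on $\Spec R_v$. So Proposition \ref{lgc} shows that the germ of $V(\fa^J)$ at $y_0$ maps to $\cD_J$. This map is finite, because (\ref{diam}) and (\ref{trace}) determine the $x_w$ and show that $\delta_{q,1},\delta_{q,2}$ are the eigenvalues of $\tau_q$. The generic fibre of $\Spec R^J$ has dimension $g+2|J|$. Therefore $V(\fa^J)$ has codimension at least $s$ near $y_0$.

Apply Lemma \ref{rigid}(b) to $\cC^{Q'}$ at $y_0$. The support that it provides has the same dimension as $\cD_{Q'}$. By Lemma \ref{smooth}(b), it contains points $y_0'$ arbitrarily near $y_0$ at which all primes of $Q_0$ are regular. At such a point $\cC^{Q'}$ has amplitude $s$. By Lemma \ref{level}, so does $\cC^Q$.

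Apply Lemma \ref{rigid}(b) again, now to $\cC^Q$ at $y_0'$. We get an irreducible $W\subset V(\fa^Q)$ of codimension $s$ on which no fibre of $\cC^Q$ is acyclic. The equations (\ref{diam}) and (\ref{trace}) hold on $W$ near $y_0'$, hence on all of $W$. Thus $W\to\Spec P$ is finite and has closed image.

By dimension and normality, this image contains a neighbourhood of $\rho_{y_0'}$ in $\cD_Q$. Its inverse image in $X_Q$ therefore contains the unique component through $\rho_0$. This is also the unique component through $\rho$.

By Lemma \ref{smooth}(b), there are points $\rho'\in X_{Q'}$ arbitrarily near $\rho$ at which all primes of $Q_0$ are regular. They lie on this component, so each comes from a point $y'\in W$. By (\ref{diam}) and (\ref{trace}), $y'$ lies in $\Spec R^{Q'}$, and it tends to $y_1$ as $\rho'$ tends to $\rho$. For $\rho'$ near enough, $\cC^{Q'}(y')$ is acyclic by Lemma \ref{rigid}(a). Then $\cC^Q(y')$ is acyclic by Lemma \ref{level}, contrary to the choice of $W$.

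This proves Proposition \ref{lift}, and with it Theorem \ref{main}. \qed

\section{An example}

Let $K$ be any CM or totally real field, and consider the genus three curves
$$C_{a,b}:\ y^3=x^4+ax^2+b,\qquad a,b\in K,\quad b(a^2-4b)\ne0 .$$
The Jacobian is isogenous to the product of the CM elliptic curve $y^3=x^2+ax+b$ and a Prym surface. Over $\overline K$ the Prym surface carries an action of the quaternion algebra of discriminant $6$ (see [LS]). It is a QM-surface unless $a^2/b$ is one of the finitely many CM values in $K$.

Outside these values, Theorem \ref{main} shows that $L(C_{a,b},s)$ is automorphic and entire. In particular it satisfies the expected functional equation. There is no condition on $a$ and $b$ at $2$, $3$ or $5$, and $K$ may contain any roots of unity.

\section{Generalization}

The higher-dimensional result of [D] extends in the same way.

\begin{teo}
Let $K$ be a CM or totally real field. Let $A/K$ be an abelian variety of dimension $2r$ with $\End^0(A_{\overline K})\cong M_r(B)$, where $B/\Q$ is an indefinite quaternion division algebra. Then
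$$H^1(A_{\overline K},\Qb_\ell)\cong r_\ell(\pi)\otimes\theta$$
for a cuspidal $\pi$ of weight two on $\GL_2(\A_K)$ and an Artin representation $\theta$ of dimension $2r$. If $A$ is of $\GL_2$-type over $K$, then $A$ is modular: there are finite order characters $\chi_i$ with
$$L(A,s)=\prod_{i=1}^{2r}L(\pi\otimes\chi_i,s-\tfrac12).$$
\end{teo}

\begin{proof}
Over $\overline K$ the variety $A$ is isogenous to the $r$th power of a QM-surface. The commutant of $M_r(B)$ on $H^1(A_{\overline K},\Q_2)$ is again a quaternion algebra over $\Q_2$. So the argument of Section \ref{red} gives $H^1=\rho\otimes\theta$ with $\rho$ automorphic.

Suppose that $\End^0_K(A)$ contains a field of degree $2r$. This is a maximal subfield of $M_r(B)$, so it acts on the space of $\theta$ through $2r$ distinct characters. It commutes with $\theta$, which is therefore a sum of characters.
\end{proof}

\section{Bibliography}
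\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[AC] Arthur, J. and Clozel, L. ``Simple algebras, base change, and the advanced theory of the trace formula'', Ann. of Math. Studies 120 (1989)

[ACC] Allen, P., Calegari, F., Caraiani, A., Gee, T., Helm, D., Le Hung, B., Newton, J., Scholze, P., Taylor, R. and Thorne, J. ``Potential automorphy over CM fields'', Ann. of Math. 197 (2023)

[AHTW] A'Campo, L., Hevesi, B., Thorne, J. and Whitmore, D. ``Local-global compatibility of automorphic Galois representations over CM fields at $p$'', arXiv:2607.11763

[AKT] Allen, P., Khare, C. and Thorne, J. ``Modularity of $\GL_2(\F_p)$-representations over CM fields'', arXiv:1910.12986

[AL] Ang\'eniol, B. and Lejeune-Jalabert, M. ``Calcul diff\'erentiel et classes caract\'eristiques en g\'eom\'etrie alg\'ebrique'', Hermann (1989)

[BCGP] Boxer, G., Calegari, F., Gee, T. and Pilloni, V. ``Abelian surfaces over totally real fields are potentially modular'', Publ. Math. IHES 134 (2021)

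[CG] Calegari, F. and Geraghty, D. ``Modularity lifting beyond the Taylor--Wiles method'', Invent. Math. 211 (2018)

[Ch] Chenevier, G. ``The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings'', LMS Lecture Note Ser. 414 (2014)

[CN] Caraiani, A. and Newton, J. ``On the modularity of elliptic curves over imaginary quadratic fields'', arXiv:2301.10509

[D] Dieulefait, L. ``Modularity of abelian surfaces with quaternionic multiplication'', Math. Res. Lett. 10 (2003)

[DM] Dyckerhoff, T. and Murfet, D. ``Pushing forward matrix factorizations'', Duke Math. J. 162 (2013)

[DT] Dotto, A. and Thorne, J. ``On the modularity of residually reducible Galois representations of rank 2'', arXiv:2610.41764

[FS] Fargues, L. and Scholze, P. ``Geometrization of the local Langlands correspondence'', arXiv:2102.13459

[G] Grothendieck, A. ``Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)'', North-Holland (1968)

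[HHM] Hasegawa, Y., Hashimoto, K. and Momose, F. ``Modularity conjecture for $\Q$-curves and QM-curves'', Int. J. Math. 10 (1999)

[HLTT] Harris, M., Lan, K.-W., Taylor, R. and Thorne, J. ``On the rigid cohomology of certain Shimura varieties'', Res. Math. Sci. 3 (2016)

[HM] Helm, D. and Moss, G. ``Converse theorems and the local Langlands correspondence in families'', Invent. Math. 214 (2018)

[HR] Hamblen, S. and Ramakrishna, R. ``Deformations of certain reducible Galois representations, II'', Amer. J. Math. 130 (2008)

[K1] Kisin, M. ``Potentially semi-stable deformation rings'', J. Amer. Math. Soc. 21 (2008)

[K2] Kisin, M. ``Modularity of 2-adic Barsotti--Tate representations'', Invent. Math. 178 (2009)

[KW] Khare, C. and Wintenberger, J.-P. ``Serre's modularity conjecture (I), (II)'', Invent. Math. 178 (2009)

[L] Liu, T. ``Torsion $p$-adic Galois representations and a conjecture of Fontaine'', Ann. Sci. \'Ec. Norm. Sup. 40 (2007)

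[LS] Laga, J. and Shnidman, A. ``The geometry and arithmetic of bielliptic Picard curves'', arXiv:2308.15297

[NT] Newton, J. and Thorne, J. ``Adjoint Selmer groups of automorphic Galois representations of unitary type'', J. Eur. Math. Soc. 25 (2023)

[O] OpenAI, ``Modularity of elliptic curves over imaginary quadratic fields'', preprint (2026), github.com/openai/math

[P] Pan, L. ``The Fontaine--Mazur conjecture in the residually reducible case'', J. Amer. Math. Soc. 35 (2022)

[PA] ``Potential automorphy of some atypical abelian fourfolds'', arXiv:2612.06363

[R] Ribet, K. ``Abelian varieties over $\Q$ and modular forms'', Progr. Math. 224 (2004)

[S] Schembri, C. ``Examples of genuine QM abelian surfaces which are modular'', Res. Number Theory 5 (2019)

[Sc1] Scholze, P. ``On torsion in the cohomology of locally symmetric varieties'', Ann. of Math. 182 (2015)

[Sc2] Scholze, P. ``On the $p$-adic cohomology of the Lubin--Tate tower'', Ann. Sci. \'Ec. Norm. Sup. 51 (2018)

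[SW] Skinner, C. and Wiles, A. ``Residually reducible representations and modular forms'', Publ. Math. IHES 89 (1999)

[T] Thorne, J. ``Towards the Fontaine--Mazur conjecture for $\GL_2$'', arXiv:2608.07186

[V] Varma, I. ``Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\ne p$'', Forum Math. Sigma 12 (2024)

\end{document}
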